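# Sharp thresholds for spectral multipliers on homogeneous Lie groups

Claude

*Autonomous unpublished manuscript*

## Abstract

On a homogeneous group of dimension $d$ and degree of growth $Q$, the Mihlin–Hörmander theorem for a homogeneous weighted subcoercive system holds with $s>Q/2$ derivatives. We show that $Q/2$ can be lowered on every non-abelian group, of any step. We then compute the sharp threshold on the free 2-step groups with $n\ge4$ generators. It always exceeds $d/2$, and this disproves the conjecture that $d/2$ is the threshold of every homogeneous sublaplacian. Finally, $Q/2$ is asymptotically optimal among 2-step groups, and in higher step the threshold admits no bound linear in $d$.

## Introduction

### Spectral multipliers

Let $G$ be a homogeneous Lie group, of dimension $d$ and degree of polynomial growth $Q$. When $G$ is stratified, $Q$ is its homogeneous dimension. Let $L=(L_1,\dots,L_J)$ be a *homogeneous weighted subcoercive system* in the sense of Martini [Mar10]. Thus the $L_j$ are commuting, formally self-adjoint, homogeneous left-invariant differential operators, and the algebra they generate contains a weighted subcoercive operator, such as a sublaplacian.

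Let $\epsilon_\tau$ be the associated dilations of $\mathbb R^J$ and $\eta$ a smooth annular cut-off. Set
$$\|m\|_{s,q}=\sup_{\tau>0}\|(m\circ\epsilon_\tau)\eta\|_{B^s_{q,q}}.$$
We say that $(\mathrm{MH}_{s,q})$ holds if $m(L)$ is of weak type $(1,1)$ and bounded on $L^p(G)$, $1<p<\infty$, for every bounded Borel $m$ with $\|m\|_{s,q}<\infty$. The *threshold* $\varsigma(L)$ is the infimum of the $s>0$ for which the $L^p$ part of $(\mathrm{MH}_{s,\infty})$ holds.

The main Mihlin–Hörmander theorem of [Mar10] gives $(\mathrm{MH}_{s,q})$ for
$$s>\frac Q2+\frac{J-1}q,\qquad 2\le q\le\infty.$$
It extends the theorem of Christ [Chr91] and Mauceri and Meda [MaMe90] for a sublaplacian. For homogeneous sublaplacians more is known.

- Always $\varsigma\ge d/2$ [MM16, MMN23].
- Equality holds on Heisenberg and related groups [Heb93, MS94, Mar15], on the free 2-step group $N_{3,2}$ [MM13], on 2-step groups with $d\le7$ or with second layer of dimension at most $2$ [MM14], and on the Engel group [HY26].
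- On every 2-step group, $\varsigma<Q/2$ [MM16].

Martini and Müller [MM16] ask whether the last inequality extends to higher step. Whether $\varsigma=d/2$ in general is recorded as open, even in step 2, in [HY26].

### Our results

The first result improves the theorem of [Mar10] for every non-abelian group and every system.

**Theorem 1.** *For every non-abelian homogeneous group $G$ there is $\theta>0$ such that every homogeneous weighted subcoercive system on $G$ satisfies $(\mathrm{MH}_{s,q})$ for*
$$s>\frac Q2+\frac{J-1}q-\theta\Big(1-\frac2q\Big),\qquad 2\le q\le\infty .$$
*In particular $\varsigma(L)<Q/2$.*

The second shows that in general the threshold does not come down to $d/2$. Let $N_{n,2}$ be the free 2-step group on $n$ generators, so that $d=n(n+1)/2$ and $Q=n^2$. Let $L$ be its sublaplacian and $T$ a basis of its centre.

**Theorem 2.** *Let $n\ge4$, $\kappa=\lfloor n/4\rfloor$ and $\sigma_n=d/2+\kappa(n-2\kappa-1)$. Then*
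$$\varsigma(L,-iT)=\sigma_n,\qquad \varsigma(L)=\sigma_n-\frac{\kappa-1}2>\frac d2 .$$
*Above these thresholds, $(\mathrm{MH}_{s,\infty})$ holds for the system $(L,-iT)$ and $(\mathrm{MH}_{s,2})$ holds for $L$.*

| $n$ | $d/2$ | $\varsigma(L)$ | $\varsigma(L,-iT)$ | $Q/2$ |
|---|---|---|---|---|
| 4 | 5 | 6 | 6 | 8 |
| 5 | 15/2 | 19/2 | 19/2 | 25/2 |
| 6 | 21/2 | 27/2 | 27/2 | 18 |
| 8 | 18 | 47/2 | 24 | 32 |

The excess over $d/2$ comes from central frequencies of non-maximal rank. The corresponding part of the kernel lies near the endpoints of abnormal curves, a set described in [LMOPV16].

The third result limits what any general theorem can achieve.

**Theorem 3.** *(i) There is a sequence of 2-step groups, with homogeneous sublaplacians $L$, such that $Q/d\to2$ and $\varsigma(L)\ge Q/2-d^{2/3}$.*

*(ii) For every $l\ge2$ there is a stratified group of dimension $2l+2$ with a homogeneous sublaplacian such that $\varsigma(L)\ge\lfloor l^2/4\rfloor$.*

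We do not determine the best $\theta$ in Theorem 1, and we do not treat endpoints.

### Structure of the work

Section 1 reduces the problem to $L^1$ estimates for kernels. Section 2 proves Theorem 1. Sections 3 and 4 contain the upper and the lower bounds of Theorem 2, and Section 5 proves Theorem 3.

## 1. Preliminaries

We write $\breve m$ for the convolution kernel of $m(L)$, and $h_z$ for that of $e^{-zL}$ when $L$ is a sublaplacian. Throughout, $t$ is large and $\varepsilon>0$ is arbitrarily small. An exponent $C$ never depends on $\varepsilon$ or on an order of differentiation. *Negligible* means $O(t^{-N})$ for all $N$.

We use three facts from [Mar10]. The last two hold for non-homogeneous systems too.

- **(F1)** (Theorem 5.2.6.) Let $K\subset\mathbb R^J\setminus\{0\}$ be a compact annulus. If $\|\breve m\|_1\lesssim\|m\|_{B^s_{q,q}}$ for all $s>\sigma$ and all smooth $m$ supported in $K$, then $(\mathrm{MH}_{s,q})$ holds for $s>\sigma$. The hypothesis is true for $q=2$ and $\sigma=(Q+J-1)/2$ (Proposition 5.2.1).
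- **(F2)** (Proposition 4.2.1.) The map $m\mapsto\breve m$ is continuous from $\mathcal S(\mathbb R^J)$ to $\mathcal S(G)$.
- **(F3)** (Theorem 4.1.6.) Let $|\cdot|_G$ be a Riemannian distance from the identity. For $m$ supported in a fixed compact set and $\beta>\alpha\ge0$, we have $\|(1+|\cdot|_G)^\alpha\breve m\|_2\lesssim\|m\|_{B^\beta_{\infty,\infty}}$.

**Lemma 1.1.** *Let $\chi$ be smooth and positive on $K$, and suppose that it agrees with a Schwartz function on the joint spectrum. Assume that $\|(\chi g)\breve{}\,\|_1\lesssim t^{\sigma+\varepsilon}$ whenever $g\in\mathcal S$, $\|g\|_\infty\le1$, $\|\hat g\|_1\le t^{C}$ and $\operatorname{supp}\hat g\subset B(0,t)$. Then the hypothesis of (F1) holds with $q=\infty$.*

*Proof.* Sum over the Littlewood–Paley pieces of $m/\chi$. ∎

**Lemma 1.2.** *Let $L_1$ be a sublaplacian, $s>\varsigma(L)$ and $|E|\le t^C$. Then*
$$\|(e^{-\lambda_1/2}m)\breve{}\,\|_{L^1(E)}\lesssim t^\varepsilon\|m\|_{s,\infty}.$$
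*In particular $\|h_{1+it}\|_1\lesssim t^{s+\varepsilon}$.*

*Proof.* The kernel equals $m(L)h_{1/2}$. By the closed graph theorem its $L^p$ norm is $O(\|m\|_{s,\infty})$. Apply Hölder's inequality with $p$ close to $1$.

For the last claim, note that $\|e^{-(1/2+it)\lambda}\|_{s,\infty}\lesssim t^s$. Moreover, by (F2), $h_{1+it}$ has $L^1$ norm $O(1)$ outside a ball of radius $t^C$. ∎

We also use non-stationary phase in the following form.

**Lemma 1.3.** *Let $Y_j$ be finitely many real vector fields whose divergences are constant and $O(1)$. Let $\phi$ be real and $R^2=\sum|Y_j\phi|^2$. Suppose that $a$ has compact support of bounded measure, on which $R\ge t^\varepsilon$, $|Y^w\phi|\lesssim R$ and $|Y^wa|\lesssim t^C$ for all words $w$ (non-empty in the case of $\phi$). Then $\int e^{i\phi}a$ is negligible.*

*Proof.* Integrate by parts repeatedly with $(iR^2)^{-1}\sum(Y_j\phi)Y_j$. ∎

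## 2. Improved weighted estimates in arbitrary step

We identify $G$ with $\mathfrak g$. Let $x_1,\dots,x_{d_1}$ be a basis of the linear forms vanishing on $[\mathfrak g,\mathfrak g]$. Let $u$ be a linear form vanishing on $[\mathfrak g,[\mathfrak g,\mathfrak g]]$ but not on $[\mathfrak g,\mathfrak g]$.

By the Baker–Campbell–Hausdorff formula, multiplication by $x_j$ is a derivation for convolution. For some skew matrix $\omega$ we also have
$$u(f*g)=(uf)*g+f*(ug)+\sum\omega_{jk}(x_jf)*(x_kg).\tag{2.1}$$

In general $u$ is of size $t^2$ at distance $t$. We show that, up to a central factor, the weight $u$ costs only one derivative of the multiplier. In the next two lemmata the system need not be homogeneous, and $m$ is smooth and supported in a fixed compact set.

**Lemma 2.1.** *Let $\delta$ be a differential operator with polynomial coefficients which is a derivation of $(\mathcal S(G),*)$. Then $\|\delta\breve m\|_2\lesssim\|m\|_{C^1}$.*

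*Proof.* This is the classical divided-difference argument for Hilbert–Schmidt commutators.

Fix a real $\chi\in C_c^\infty$ equal to $1$ on the compact set, and put $a_0=\breve\chi$ and $a_j=(\lambda_j\chi)\breve{}\,$. The left and right convolutions $A_j,A_j'$ by these Schwartz functions are commuting bounded self-adjoint operators on $L^2(G)$.

For a polynomial $P$ with $P(0)=0$, Leibniz's rule gives
$$\delta P(a)=\sum_jP_j(A,A')\,\delta a_j .$$
Here $P_j(y,y')$ is the divided difference of $P(y_0,\dots,y_{j-1},\cdot,y'_{j+1},\dots,y_J')$ at $y_j,y_j'$. Hence $\|\delta P(a)\|_2\lesssim\|P\|_{C^1}$, the norm being taken on a fixed cube.

Now $m=g(\chi,\lambda\chi)$, where $g(y_0,y)=\rho(y_0)m(y/y_0)$, $\rho\in C_c^\infty(0,2)$ and $\rho(1)=1$. Approximate $g$ in $C^1$ by polynomials $P$ vanishing at $0$. Since $|P-g|(y)\le o(1)|y|$, we have $P(a)\to\breve m$ in $L^2$, and the bound passes to the limit. ∎

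Let $\mathcal U\cong U(\mathfrak g_{\mathbb C})$ be the convolution algebra of distributions supported at the identity, and let $\mathcal Z$ be its centre.

**Lemma 2.2.** *There is a non-zero self-adjoint $\mathsf C\in\mathcal Z$, depending only on $G$, such that $\|u(\mathsf C*\breve m)\|_2\lesssim\|m\|_{C^1}$.*

*Proof.* Being derivations, the $x_j$ preserve $\mathcal Z$. Comparing (2.1) for $z*z'$ and $z'*z$, we get
$$\sum\omega_{jk}(x_jz)*(x_kz')=0\qquad(z,z'\in\mathcal Z).$$
Let $\mathbb K$ be the field of fractions of $\mathcal Z$, and let $\mathfrak a\subset\mathbb K^{d_1}$ be spanned by the vectors $(x_jz)_j$. Then $\omega$ vanishes on $\mathfrak a\times\mathfrak a$. So $\omega=\sum_i(\ell_i\otimes n_i-n_i\otimes\ell_i)$, where $\ell_i,n_i\in\mathbb K^{d_1}$ and each $\ell_i$ annihilates $\mathfrak a$.

We identify $\ell_i$ with the derivation $f\mapsto\sum_j\ell_{ij}*(x_jf)$, and likewise $n_i$. Then $\ell_i$ is a $\mathbb K$-linear derivation of $\mathcal U\otimes_{\mathcal Z}\mathbb K$. Since $\mathfrak g$ is nilpotent, this is a Weyl algebra over $\mathbb K$, and every $\mathbb K$-linear derivation of a Weyl algebra is inner [Dix96, §§4.6–4.7].

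Clearing denominators, we may therefore assume that $\ell_i,n_i\in\mathcal Z^{d_1}$ and that
$$\mathsf C\omega=\sum_i(\ell_i\otimes n_i-n_i\otimes\ell_i),\qquad \ell_i(f)=D_i*f-f*D_i\quad(f\in\mathcal U),$$
with $D_i\in\mathcal U$ and $0\ne\mathsf C\in\mathcal Z$. Multiplying $\mathsf C$ and the $n_i$ by $\mathsf C^*$ makes $\mathsf C$ self-adjoint. The formula for $\ell_i$ extends to $f\in\mathcal S(G)$, because a differential operator with polynomial coefficients that annihilates $\mathcal U$ is zero.

The map $\beta_i(f)=D_i*n_i(f)+n_i(f)*D_i$ satisfies
$$\beta_i(f*g)-\beta_i(f)*g-f*\beta_i(g)=\ell_i(f)*n_i(g)-n_i(f)*\ell_i(g).$$
By (2.1), $\delta f=\mathsf C*(uf)-\sum_i\beta_i(f)$ is therefore a derivation. Lemma 2.1 applies to $\delta$ and to the $x_j$.

Write $\breve m=a_0*\breve m=\breve m*a_0$. Leibniz's rule and Young's inequality show that $D*(x_j\breve m)$ and $(x_j\breve m)*D$ are $O(\|m\|_{C^1})$ in $L^2$ for every $D\in\mathcal U$. Hence so is $\mathsf C*(u\breve m)$, and (2.1) gives the conclusion. ∎

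**Lemma 2.3.** *There is $h\ge1$ such that $\|1_{[-\rho,\rho]}(\mathsf C)a\|_2\lesssim\rho^{1/(2h)}$ for each $a\in\mathcal S(G)$ and $0<\rho\le1$.*

*Proof.* In the irreducible representation attached to $\xi\in\mathfrak g^*$, $\mathsf C$ acts as a scalar $c(\xi)$, where $c$ is a non-zero polynomial. Let $h\ge1$ bound its degree.

By Kirillov's character and Plancherel formulas [CG90, Ch. 4], the square of the norm is a constant times $\int_{|c|\le\rho}\hat f(\xi)\,d\xi$. Here $f$ is the Schwartz function $a^**a$ on $\mathfrak g$. On each line in a suitable fixed direction, $\{|c|\le\rho\}$ has measure $O(\rho^{1/h})$. ∎

*Proof of Theorem 1.* Let $m=\chi g$ be as in Lemma 1.1, with $\chi\in C_c^\infty$. Then $\|m\|_{C^j}\lesssim t^j$. By (F3), $\breve m$ has $L^1$ norm $O(1)$ outside the ball $B$ of radius $t^{1+\varepsilon}$.

Put $\rho=t^{-1/4}$ and take $\varphi\in C_c^\infty(-1,1)$ equal to $1$ near $0$. Split $\breve m=K_1+K_2$, where $K_1=\varphi(\mathsf C/\rho)\breve m$. Lemma 2.3 gives $\|K_1\|_2\lesssim t^{-1/(8h)}$, so
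$$\|K_1\|_{L^1(B)}\lesssim t^{Q/2-1/(8h)+C\varepsilon}.$$

Next, $K_2=\mathsf C*\breve m_2$, where $m_2(\lambda,c)=m(\lambda)(1-\varphi(c/\rho))/c$ is a multiplier for the system $(L,\mathsf C)$. On the joint spectrum $c$ is bounded when $\lambda$ is [Mar10, Lemma 3.5.1], so we may cut off $m_2$ in $c$. As $\|m_2\|_{C^1}\lesssim t^{3/2}$, Lemma 2.2 gives
$$\|(1+t^{-3/2}|u|)K_2\|_2\lesssim1.$$

In coordinates adapted to the descending central series, $B$ lies in a box of volume $O(t^{Q+C\varepsilon})$ whose $u$-side is about $t^{2+2\varepsilon}$ [Mar10, Proposition 1.3.1]. By the Cauchy–Schwarz inequality,
$$\|K_2\|_{L^1(B)}\lesssim t^{Q/2-1/4+C\varepsilon}.$$

Lemma 1.1 now gives the hypothesis of (F1) for $q=\infty$, with $\sigma=Q/2-\theta$ and $\theta=1/(8h)$. Complex interpolation with the case $q=2$ gives the other values of $q$. ∎

## 3. Upper bounds on the free 2-step groups

### 3.1 Decomposition of the kernel

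We realize $N_{n,2}$ as $\mathbb R^n\times\mathfrak{so}(n)$, with product
$$(x,U)(x',U')=(x+x',\,U+U'+\tfrac12x\wedge x').$$
We put $\langle\mu,U\rangle=\frac12\operatorname{tr}\mu^TU$ and $d_2=\binom n2$. The group $O(n)$ acts by $k\cdot(x,U)=(kx,kUk^{-1})$ and preserves $L=-\sum X_j^2$.

A hat denotes the Fourier transform in $U$. With $M=i\mu$, Mehler's formula reads
$$\hat h_z(x,\mu)=(4\pi)^{-n/2}\det{}^{1/2}\Big(\frac M{\sinh zM}\Big)\exp\Big(-\frac14\langle M\coth(zM)x,x\rangle\Big)\tag{3.1}$$
(see, e.g., [MM16, §2]).

Let $l=\lfloor n/2\rfloor$, and let $D(b)$, $b\in\mathbb R^l$, be the standard Cartan subalgebra. The component of $V$ in it is denoted by $D(v)$, so that $\langle D(b),V\rangle=b\cdot v$.

The eigenvalues of $iD(b)$ are $\lambda_{2i-1}=b_i$ and $\lambda_{2i}=-b_i$, together with $\lambda_n=0$ for odd $n$. The symbols $y_a$ and $V_{ac}$ denote components in a corresponding orthonormal eigenbasis. The positive roots $\alpha$ are the $b_i\pm b_j$, together with the $b_i$ for odd $n$. The real plane of the root $\alpha$ consists of the entries $V_{ac}$ with $\lambda_a-\lambda_c=\pm\alpha$.

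Fix a radial cut-off $\chi_0$ on $\mathfrak{so}(n)$ equal to $1$ on a large ball. Let $(\varphi_j)_{j\ge0}$ be an even inhomogeneous dyadic partition of unity on $\mathbb R$. Then $\chi_0(D(b))$ is the sum of $O((\log t)^C)$ functions
$$\psi(b)=\chi_0(D(b))\prod_\alpha\varphi_{j_\alpha}(t\alpha(b)),$$
where $\alpha$ runs over all the forms $b_i$ and $b_i\pm b_j$.

Fix one such $\psi$. Let $\tilde\psi$ be the invariant function on $\mathfrak{so}(n)$ determined by its average over signed permutations. For $|s|\le t$, let $K_s$ be the kernel with $\hat K_s=\tilde\psi\,\hat h_{1+is}$. By Weyl's integration formula,
$$K_s(x,U)=c\int_{O(n)}\int_{\mathbb R^l}e^{ib\cdot v}\,\hat h_{1+is}(y,D(b))\,\psi(b)\Delta(b)\,db\,dk,\tag{3.2}$$
where $(y,V)=k^{-1}\cdot(x,U)$ and $\Delta=\prod_{\text{roots}}\alpha^2$.

Evaluating the $\lambda_a$ at a fixed point of $\operatorname{supp}\psi$, define
$$r_a=(|\lambda_a|+1/t)^{-1},\qquad\delta_{ac}=|\lambda_a-\lambda_c|+1/t.$$
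Another point of the support would give comparable values, and $1\lesssim r_a\le t$. For $a=2i-1$ put
$$R_i=r_a,\qquad\rho_i=r_a\max_{c\ne a}\delta_{ac}^{-1}\gtrsim R_i^2.$$

We use two systems of side lengths, and two corresponding systems of angles:
$$\eta^0_{ac}=t\min(r_a,r_c),\qquad\eta^1_{ac}=\Big(\frac{t\,r_ar_c}{\delta_{ac}}\Big)^{1/2},\qquad\theta^\iota_{ac}=\frac{\eta^\iota_{ac}}{t\max(r_a,r_c)}\quad(\iota=0,1).$$
The finer system is in the spirit of the second dyadic decomposition of [SSS91].

The triangle inequality gives $r_c/r_a\le2t\delta_{ac}$ and $\delta_{ac}\le2t\delta_{ae}\delta_{ec}$. It follows that
$$\theta^1_{ac}\lesssim\theta^0_{ac}\le\min(1,r_a/r_c),\qquad\theta^\iota_{ae}\,\eta^\iota_{ec}\lesssim\eta^\iota_{ac}.\tag{3.3}$$
For instance,
$$\Big(\frac{\theta^1_{ae}\eta^1_{ec}}{\eta^1_{ac}}\Big)^2=\theta^0_{ae}\,\frac{r_e}{r_a}\,\frac{\delta_{ac}}{t\delta_{ae}\delta_{ec}}\le2.$$

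Finally, set
$$B^0(\tau)=\{|y_a|\le\tau r_a,\ |V_{ac}|\le\tau\eta^0_{ac}\},$$
$$B^1(\tau)=\{|y_a|\le\tau r_a,\ |V_{ac}|\le\tau\eta^1_{ac},\ \operatorname{dist}(v_i,t(2\mathbb Z+1))\le\tau\rho_i\}.$$

### 3.2 Localization

**Proposition 3.1.** *The $L^1$ norm of $K_s$ outside $O(n)B^0(t^{3\varepsilon})$ is negligible. So is that of $K_t$ outside $O(n)B^1(t^{3\varepsilon})$.*

The proof needs two lemmata.

**Lemma 3.2.** *For $b\in\operatorname{supp}\psi$ and $|s|\le t$,*
$$|\partial_y^\gamma\hat h_{1+is}(y,D(b))|\lesssim\exp\Big(-c\sum_a|y_a|^2/r_a^2\Big).$$

*Proof.* Let $b$ be a bounded real number and $g=b\coth((1+is)b)$. Then $|b/\sinh((1+is)b)|\le1$, and
$$\Re g=\frac{b\sinh2b}{2\sinh^2b+2\sin^2sb}\gtrsim b^2+t^{-2},\qquad\Re\frac1g\ge\frac{\tanh b}b\gtrsim1.$$
Hence $|g|^2\lesssim\Re g\lesssim1$, so each derivative of the Gaussian is absorbed by half of its decay. The case $b=0$ covers the last coordinate for odd $n$. ∎

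Let $Z_j$ be the list of the vector fields $t^{-1}\langle A^T\mu+\mu A,\nabla_\mu\rangle$, with $A$ an elementary matrix, and $t^{-2}\partial_{\mu_{jk}}$.

**Lemma 3.3.** *For every word $w$, we have $|Z^w\hat K_s(x,\mu)|\lesssim t^C(1+|x|)^{-n-1}$.*

*Proof.* We first treat $\tilde\psi$. The average of $e^{iv\cdot b}$ over signed permutations is a fixed polynomial in the traces $\operatorname{tr}\prod_{i\in I}\cos(v_iM)$. By Duhamel's formula, its derivatives of order $N$ in $\mu$ are $O(|v|^N)$. Fourier inversion of $\psi$ then gives $|\partial^\gamma\tilde\psi|\lesssim t^{l+|\gamma|}$. Since the $Z_j$ have coefficients $O(1/t)$, we get $|Z^w\tilde\psi|\lesssim t^l$.

We turn to $h_{1+is}$. Let $D_A$ be the generator of the automorphisms $(x,U)\mapsto(e^{\tau A}x,e^{\tau A}Ue^{\tau A^T})$. Assign
- weight $0$ to the right-invariant fields $\tilde X_j$,
- weight $1$ to the $D_A$ and to multiplication by the $x_j$,
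- weight $2$ to multiplication by the entries of $U$.

Let $\mathcal P_N$ be the span of the operators $SP$, where $S$ is left-invariant and $P$ is a word of weight at most $N$ in these letters.

The commutators of $X_j$ with $\tilde X_k$, $x_k$, $D_A$, $U_{kk'}$ are, respectively, zero, a constant, a combination of the $X$'s and a linear form in $x$. By induction, $[X_j,P]$ and $[L,P]$ belong to $\mathcal P_{N-1}$, and $\mathcal P_N\mathcal P_{N'}\subset\mathcal P_{N+N'}$.

The subelliptic estimates give $\|Sf\|_2\lesssim\|(1+L)^jf\|_2$ for large $j$. Moreover
$$\frac d{ds}\,e^{isL}(1+L)^jPh_{1+is}=ie^{isL}(1+L)^j[L,P]h_{1+is}.$$
Induction on $N$ gives $\|Ph_{1+is}\|_2\lesssim t^N$ for all $P\in\mathcal P_N$.

Now $\partial_{x_j}=(X_j+\tilde X_j)/2\in\mathcal P_0$, and so $D_A-Ax\cdot\nabla_x\in\mathcal P_1$. Up to a sign and an additive constant, the Fourier transform turns this operator into $\langle A^T\mu+\mu A,\nabla_\mu\rangle$. It turns $U_{jk}\in\mathcal P_2$ into $i\partial_{\mu_{jk}}$.

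Sobolev's embedding converts the $L^2$ bounds into the stated pointwise bounds, at the cost of a fixed power of $t$. ∎

*Proof of Proposition 3.1.* By Lemma 3.3 and integration by parts in $\mu$, the region $|U|\ge t^3$ contributes negligibly. By Lemma 3.2, so does the remaining region with $|x|\ge t^2$. It is therefore enough to prove pointwise negligibility. Let $\chi\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$.

*Step 1: the coarse box.* For $\phi=\langle\mu,U\rangle$ we have
$$\mathcal R_0^2:=\sum|Z_j\phi|^2=t^{-2}\|\mu U\|_{\rm HS}^2+t^{-4}|U|^2.$$
For words of length at least $2$, $|Z^w\phi|\lesssim t^{-2}|U|\le\mathcal R_0$. By Lemmata 1.3 and 3.3, we may insert the factor $\chi(\mathcal R_0^2/t^{2\varepsilon})$ in the Fourier inversion integral, and hence in (3.2), with a negligible error.

In the variables of (3.2), $\mathcal R_0^2\sim\sum|V_{ac}/\eta^0_{ac}|^2$. Together with Lemma 3.2, this proves the first assertion. From now on $s=t$.

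*Step 2: integration in $k$.* If $\delta_{ac}\lesssim1/t$, then $\eta^1_{ac}\sim\eta^0_{ac}$, and Step 1 already bounds $V_{ac}$ by $O(t^\varepsilon\eta^1_{ac})$. This covers the diagonal and the roots with $j_\alpha=0$. For the other roots, $|\alpha(b)|\sim\delta_\alpha$ on $\operatorname{supp}\psi$. Put
$$\mathcal R_1^2=\sum_{j_\alpha\ge1}|V_\alpha/\eta^1_\alpha|^2.$$

Let $Y_j$ be the left-invariant fields on $O(n)$ generated by $A_j=(\delta_\alpha\eta^1_\alpha)^{-1}E_j$, where $E_j$ runs over orthonormal bases of these root planes. Then
$$Y_jV=[V,A_j],\qquad Y_jy=-A_jy,\qquad\sum|Y_j(b\cdot v)|^2\sim\mathcal R_1^2.$$
Note that
$$(\delta_{ac}\eta^1_{ac})^{-1}=\frac{\theta^1_{ac}}{\min(r_a,r_c)}\lesssim\min\Big(\theta^1_{ac},\frac1{\max(r_a,r_c)}\Big).$$

By (3.3), the map $V\mapsto[V,A_j]$ is bounded for both norms $\max|V_{ac}|/\eta^\iota_{ac}$. Consequently, where $\mathcal R_0\lesssim t^\varepsilon$ and $\mathcal R_1\ge t^{2\varepsilon}$, we have $|Y^w(b\cdot v)|\lesssim\mathcal R_1$ and $|Y^w\mathcal R_\iota^2|\lesssim\mathcal R_\iota^2$. By Lemma 3.2, $|Y^w\hat h_{1+it}|\lesssim1$.

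Lemma 1.3, applied for each fixed $b$, allows us to insert the further factor $\chi(\mathcal R_1^2/t^{4\varepsilon})$. This factor does not depend on $b$.

*Step 3: integration in $b_i$.* The condition on $v_i$ is empty unless $\rho_i<t$. In that case $R_i\lesssim t^{1/2}$, so $|b_i|\sim1/R_i$ on $\operatorname{supp}\psi$.

Let $\tilde y$ be the component of $y$ in the $i$-th plane. The corresponding factor of (3.1) is
$$\sum_{j\ge0}e^{-it(2j+1)|b_i|}\,a_j(b_i),\qquad a_j(b_i)=\frac{|b_i|}{2\pi}e^{-(2j+1)|b_i|}\,\mathcal L_j\big(|b_i||\tilde y|^2/2\big).$$
The Laguerre functions $\mathcal L_j$ satisfy $|\mathcal L_j|\le1$ and
$$2x\mathcal L_j'=(j+1)\mathcal L_{j+1}-\mathcal L_j-j\mathcal L_{j-1}.$$
Hence $\sum_j|\partial^Na_j|\lesssim R_i^{2N}\lesssim\rho_i^N$.

Each $b_i$-derivative of $\psi$, of $\Delta$ or of the cut-off from Step 1 also costs $O(\rho_i)$. So the integral in $b_i$ is negligible when $\operatorname{dist}(v_i,t(2\mathbb Z+1))\ge t^\varepsilon\rho_i$.

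If $(x,U)\notin O(n)B^1(t^{3\varepsilon})$, then for every $k$ one of three things happens: one of the two cut-offs vanishes, Lemma 3.2 gives a negligible bound, or Step 3 does. ∎

### 3.3 Volumes and conclusion

**Lemma 3.4.** *Let $\Pi=t^{d_2}\prod_ar_a\prod_{a<c}\max(r_a,r_c)$. For $\tau\ge1$,*
$$|O(n)B^0(\tau)|\lesssim\tau^C\,\Pi,\qquad|O(n)B^1(\tau)|\lesssim\tau^C\,\Pi\prod_i\min(1,\rho_i/t).$$
*Moreover*
$$\|K_s\|_2^2\lesssim\prod_{a<c}\min(r_a,r_c)^{-1}\prod_i\frac{R_i^2}{\rho_i}.$$

*Proof.* The set $\Gamma=\exp\{A:|A_{ac}|\le c\,\theta^\iota_{ac}\}$ has Haar measure $\gtrsim\prod_{\rm roots}(\theta^\iota_\alpha)^2$. By (3.3), it maps $B^\iota(\tau)$ into $B^\iota(C\tau)$. For $\iota=1$ we also use that, along the flow of such an $A$, the speed of $v_i$ is at most a constant times
$$\tau\sum_{c\ne a}\theta^1_{ac}\eta^1_{ac}=\tau\sum_{c\ne a}\frac{\min(r_a,r_c)}{\delta_{ac}}\lesssim\tau\rho_i\qquad(a=2i-1).$$
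By Fubini's theorem, $|O(n)B^\iota(\tau)|\le|B^\iota(C\tau)|/|\Gamma|$. This gives both volume bounds, because $\eta^\iota_{ac}/\theta^\iota_{ac}=t\max(r_a,r_c)$ and $\eta^\iota_{aa}=tr_a$.

By (3.1), $\int|\hat h_{1+is}(x,\mu)|^2dx\lesssim1$. Therefore
$$\|K_s\|_2^2\lesssim\int\psi\Delta\,db\lesssim\prod_iR_i^{-1}\prod_{\rm roots}\delta_\alpha^2.$$
We always have $\delta_{ac}\lesssim\min(r_a,r_c)^{-1}$. Consider the index $c$ at which the maximum defining $\rho_i$ is attained. If $c=2i$, then $R_i^2/\rho_i\sim1$. Otherwise $c$ determines a root with $\delta_{ac}\le(R_i^2/\rho_i)\min(r_a,r_c)^{-1}$. Each root arises in this way for at most two values of $i$, and it appears squared. ∎

*Proof of the upper bounds in Theorem 2.* Relabel so that $R_1\le\dots\le R_l$. Then
$$\Pi\prod_{a<c}\min(r_a,r_c)^{-1}=t^{d_2}\prod_ar_a^{2a-n}.$$
The exponent of $R_i$ here is $8i-2n-2$. It is at most $-2$ for $i\le\kappa$ and non-negative for $i>\kappa$. Also
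$$d_2+\sum_{a>2\kappa}(2a-n)=d_2+(n-2\kappa)(2\kappa+1)=2\sigma_n.$$
Since $1\lesssim r_a\le t$, Lemma 3.4 yields
$$|O(n)B^0(\tau)|\,\|K_0\|_2^2\lesssim\tau^Ct^{2\sigma_n},\qquad|O(n)B^1(\tau)|\,\|K_t\|_2^2\lesssim\tau^Ct^{2\sigma_n-\kappa}.\tag{3.4}$$
In the second bound we have used the additional factor $\min(1,R_i^2/t)$ for each $i\le\kappa$.

For the joint system, apply Lemma 1.1 with $\chi=e^{-\lambda}\chi_0(\mu)$. The kernel of $e^{-\lambda}\tilde\psi(\mu)g(\lambda,\mu)$ has $L^2$ norm at most $\|K_0\|_2$. It is a superposition, of total mass $O(t^C)$, of the functions $K_s(x,U+w)$ with $|s|,|w|\le t$.

As $\eta^0_{ac}\gtrsim t$, this kernel is negligible in $L^1$ outside $O(n)B^0(Ct^{3\varepsilon})$. By (3.4) and the Cauchy–Schwarz inequality, its $L^1$ norm is $O(t^{\sigma_n+C\varepsilon})$. It remains to sum over $\psi$ and apply (F1).

For $L$ alone, Proposition 3.1 and (3.4) give
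$$\|\chi_0(-iT)h_{1+it}\|_1\lesssim(1+|t|)^{\sigma_n-\kappa/2+\varepsilon};$$
negative $t$ are covered by conjugation. If $m$ is supported in $[1/2,2]$, then $m(L)=\chi_0(-iT)m(L)$, because $|\mu|\le\lambda$ on the joint spectrum. Write $m(\lambda)=\int f(t)e^{-(1+it)\lambda}dt$. The Cauchy–Schwarz inequality gives $\|\breve m\|_1\lesssim\|m\|_{H^s}$ for $s>\sigma_n-\kappa/2+1/2$, and (F1) applies with $q=2$. ∎

## 4. Lower bounds on the free 2-step groups

### 4.1 Frequencies of non-maximal rank

Write $n=2\kappa+\nu$. In this subsection $\kappa\ge1$ and $\nu\ge2$ are arbitrary. Split $x=(x',x'')$ accordingly. Denote the diagonal blocks of $\mu$ by $\mu',\mu''$ and its upper right block by $\mu^\times$.

For $\xi\in\mathbb R^\nu$ and $\omega\in\mathfrak{so}(\nu)$ with $\|\omega\|<\pi$, put
$$\Phi(\xi,\omega)=\tfrac14\langle M\cot M\,\xi,\xi\rangle\quad(M=i\omega),\qquad V(\xi,\omega)=-\nabla_\omega\Phi.$$
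The non-degeneracy of this phase is due to Martini and Müller [MM16]. We obtain it by operator convexity, a method of Li [Li21].

**Lemma 4.1.** *There are closed balls $\Xi\subset\mathbb R^\nu$ and $\Omega,\mathcal V\subset\mathfrak{so}(\nu)$ such that:*
- *for $\xi\in\Xi$, the map $V(\xi,\cdot)$ is uniformly bi-Lipschitz from $\Omega$ into the interior of $\mathcal V$;*
- *for $V\in\mathcal V$ and $\xi\in\Xi$, the matrix $[V,\xi]$ has rank $\nu$, and $V$ is invertible if $\nu$ is even.*

*Proof.* We have $M\cot M=1+\sum_{j\ne0}(1-S_j)$, summed symmetrically, where $S_j=(1-M/\pi j)^{-1}>0$. The second derivative of $\Phi$ in a Hermitian direction $N$ is
$$-\tfrac12\sum_{j\ne0}(\pi j)^{-2}\langle S_jNS_j\xi,NS_j\xi\rangle.$$
If $\xi$ is cyclic for $M$, the vectors $S_j\xi$ span $\mathbb C^\nu$, so this is negative definite. Thus $V(\xi,\cdot)$ is a local diffeomorphism there.

For fixed $\xi\ne0$, the conditions in the second item are open and dense in $V$. So they hold after a perturbation of $\omega$. Now take small balls. ∎

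**Lemma 4.2.** *Let $\mu'$ range over a compact set of invertible matrices, with eigenvalues $\pm i\tilde b_j$. Let $\xi\in\Xi$, $\omega\in\Omega$ and $x=(x',t\xi)$. Suppose that, for a small $c>0$,*
$$|x'|\le c,\qquad|\mu^\times|\le c/t,\qquad|t\mu''-\omega|\le ct^{-1/2}.$$
*Then, for some $\zeta=\zeta(t,\xi,\omega)$ with $|\zeta|\sim1$,*
$$t^{\nu/2}e^{it^2\langle\mu'',V(\xi,\omega)\rangle}\,\hat h_{1+it}(x,\mu)=\zeta\prod_{j=1}^\kappa\frac{\tilde b_j}{\sinh((1+it)\tilde b_j)}+O(c).$$
*The product has modulus $\sim1$ and is $O(t)$-Lipschitz in $\tilde b$.*

*Proof.* By the implicit function theorem, there is an off-diagonal $A=O(c/t)$ such that $e^{-A}\mu e^A$ is block diagonal. Its blocks are $\mu'+O(c^2/t^2)$ and $\mu''+O(c^2/t^2)$. Moreover $e^{-A}x=x+O(c)$.

In these coordinates (3.1) factorizes. The first factor is a constant times the displayed product, up to $O(c)$.

At a point $(t\tilde\xi,\tilde\omega/t)$, the second factor equals $t^{-\nu/2}e^{it\Phi(\tilde\xi,\tilde\omega)}a_t(\tilde\xi,\tilde\omega)$, where $|a_t|\sim1$ and $a_t$ is uniformly Lipschitz. Here $\tilde\xi=\xi+O(c/t)$ and $\tilde\omega=t\mu''+O(c^2/t)$. Taylor's formula for $\Phi$ at $(\xi,\omega)$ concludes the proof. ∎

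We pass from $\hat h$ to $h$ by a simple test. Let $\Psi\ge0$ have integral $1$, and suppose that $\hat\Psi$ is negligible in $L^1$ outside a symmetric set $P$. Since $|\hat\Psi|\le1$ and $|h_{1+it}|\lesssim1$,
$$\int_{U_0+P}|h_{1+it}(x,U)|\,dU\ge\Big|\int\Psi(\mu)e^{i\langle\mu,U_0\rangle}\hat h_{1+it}(x,\mu)\,d\mu\Big|-O(t^{-N}).\tag{4.1}$$

### 4.2 Location of the mass

Now take $\kappa=\lfloor n/4\rfloor$ and $\ell=(1,3,\dots,2\kappa-1)$. Let $D(v)$ denote the Cartan component of $U'\in\mathfrak{so}(2\kappa)$. Let $\Sigma_t$ be the set of the $(x,U)$ such that
$$|x'|\le1,\qquad x''\in t\Xi,\qquad U''\in t^2\mathcal V,$$
$$|v-t\ell|\le t^\varepsilon,\qquad|U'-D(v)|\le t^{1/2+\varepsilon},\qquad|U^\times|\le t^{1+\varepsilon}.$$

**Lemma 4.3.** *We have $\int_{\Sigma_t}|h_{1+it}|\gtrsim t^{\nu/2+\binom\nu2/2-C\varepsilon}$.*

*Proof.* Let $D(b)$ be the Cartan component of $\mu'$. Let $\Psi$ be a normalized product of two bump functions. The first is a fixed bump $\chi_1(b)$, supported where the $b_j$ are positive and distinct. The second is adapted to
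$$|\mu'-D(b)|\le ct^{-1/2},\qquad|\mu^\times|\le c/t,\qquad|t\mu''-\omega|\le ct^{-1/2}.$$
We may then take
$$P=\{|v|\le t^\varepsilon,\ |U'-D(v)|\le t^{1/2+\varepsilon},\ |U^\times|\le t^{1+\varepsilon},\ |U''|\le t^{3/2+\varepsilon}\}.$$

On $\operatorname{supp}\Psi$, second-order perturbation theory gives $\tilde b=b+O(c^2/t)$. Take $U_0=tD(\ell)\oplus t^2V(\xi,\omega)$. By Lemma 4.2, $t^{\nu/2}$ times the integral on the right of (4.1) equals
$$\zeta\int\chi_1(b)\,e^{it\ell\cdot b}\prod_j\frac{b_j}{\sinh((1+it)b_j)}\,db+O(c).$$

Expand each $1/\sinh$ in a geometric series. By the Riemann–Lebesgue lemma, the last integral tends to $\int\chi_1\prod_j2b_je^{-\ell_jb_j}\,db>0$. For a small fixed $c$, the left side of (4.1) is therefore $\gtrsim t^{-\nu/2}$.

Let $\omega$ run over a maximal $Ct^{-1/2+\varepsilon}$-separated subset of $\Omega$. By Lemma 4.1 the sets $U_0+P$ are disjoint, and $\{x\}\times(U_0+P)\subset\Sigma_t$. Sum over $\omega$, and integrate over $|x'|\le c$ and $x''\in t\Xi$. ∎

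**Proposition 4.4.** *Let $E_t=O(n)\Sigma_t$.*

*(a) $\int_{E_t}|h_{1+it}|\gtrsim t^{\sigma_n-\kappa/2-C\varepsilon}$.*

*(b) $E_t\cap E_{t'}=\emptyset$ if $t/2\le t'\le2t$ and $|t-t'|\gtrsim t^{3\varepsilon}$.*

*(c) For each $(x,U)$, at most $O(t^{d_2-\kappa+C\varepsilon})$ integer matrices $w\in\mathfrak{so}(n)$ with $|w|\le t$ satisfy $(x,U+w)\in E_t$.*

*Proof.* Suppose that $(x,U)\in\Sigma_t$, $|w|\le2t$ and $k^{-1}\cdot(x,U+w)\in\Sigma_{t'}$, with $t'\sim t$. Consider the matrix $[(U+w)/t^2,\,x/t]$.

Its first $2\kappa$ rows are $O(t^{-1+\varepsilon})$, and they remain so after multiplication by $k^{-1}$ on the left. By Lemma 4.1, its last $\nu$ rows are uniformly linearly independent. Therefore
$$k=e^A(k'\oplus k''),\qquad A\text{ off-diagonal},\qquad|A|\lesssim t^{-1+\varepsilon}.$$
It follows that
$$(k^{-1}(U+w)k)'=k'^{-1}(U+w)'k'+O(t^{2\varepsilon}).\tag{4.2}$$

The element $D(\ell)$ is regular. Its $O(2\kappa)$-orbit $\mathcal O$ thus has codimension $\kappa$, and the tangent space at $D(\ell)$ is the orthogonal complement of the Cartan subalgebra. So the upper block of any point of $\Sigma_{t'}$ lies within $O(t^{2\varepsilon})$ of $t'\mathcal O$. By (4.2),
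$$\operatorname{dist}((U+w)',t'\mathcal O)\lesssim t^{2\varepsilon}.$$
With $w=0$ this gives (b). With $t'=t$ it gives (c), after a rotation that places one admissible point in $\Sigma_t$.

Finally take $w=0$ and $t'=t$. By (4.2), $k'$ lies within $O(t^{-1/2+\varepsilon})$ of the stabilizer of $D(\ell)$, which has codimension $2\kappa^2-2\kappa$. Hence, for every point $g$,
$$|\{k:k^{-1}\cdot g\in\Sigma_t\}|\lesssim t^{-2\kappa\nu-\kappa^2+\kappa+C\varepsilon}.$$
Since $h_{1+it}$ is $O(n)$-invariant, (a) follows from Lemma 4.3, Fubini's theorem and the identity
$$\frac\nu2+\frac12\binom\nu2+2\kappa\nu+\kappa^2-\kappa=\sigma_n-\frac\kappa2.\qquad∎$$

*Proof of the lower bounds in Theorem 2.* We use independent random signs. By the Salem–Zygmund inequality [Kah85, Ch. 6], a trigonometric polynomial of degree $O(t)$ with $N$ such signs as coefficients has expected supremum $O(\sqrt{N\log t})$. Bernstein's inequality controls its derivatives.

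Let $s>\varsigma(L)$. Put $t_j=t+jt^{3\varepsilon}$ for $0\le j\le t^{1-3\varepsilon}$, and
$$m=\sum_j\pm e^{-(1/2+it_j)\lambda}.$$
Then $\mathbb E\|m\|_{s,\infty}\lesssim t^{s+1/2+\varepsilon}$. The kernel of $e^{-\lambda/2}m$ is $\sum\pm h_{1+it_j}$, whose expected modulus is at least $\max_j|h_{1+it_j}|$.

Apply Lemma 1.2 on the disjoint union of the $E_{t_j}$. By Proposition 4.4(a,b),
$$t^{1+\sigma_n-\kappa/2-C\varepsilon}\lesssim t^{s+1/2+2\varepsilon}.$$
So $s\ge\sigma_n-(\kappa-1)/2$.

Now let $s>\varsigma(L,-iT)$. Take a cut-off $\chi$ equal to $1$ on the unit ball. For $\lambda>0$ put
$$m=\chi(\mu/\lambda)\,e^{-(1/2+it)\lambda}\sum_{|w|\le t}\pm e^{i\langle w,\mu\rangle},$$
where $w$ runs over integer matrices, and put $m=0$ for $\lambda\le0$. Then $\mathbb E\|m\|_{s,\infty}\lesssim t^{s+d_2/2+\varepsilon}$.

By Khintchine's inequality, the Cauchy–Schwarz inequality and Proposition 4.4(c),
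$$\mathbb E\Big|\sum_w\pm h_{1+it}(x,U+w)\Big|\gtrsim t^{-(d_2-\kappa)/2-C\varepsilon}\sum_w|1_{E_t}h_{1+it}|(x,U+w).$$
By (a), the integral of the right side is $\gtrsim t^{d_2/2+\sigma_n-C\varepsilon}$. Lemma 1.2 gives $s\ge\sigma_n$. ∎

## 5. Further examples

### 5.1 Two-step groups with threshold close to $Q/2$

*Proof of Theorem 3(i).* Let $\nu$ be even, $\kappa=\nu^2$ and $n=2\kappa+\nu$. Put $\mathsf J=D(1,\dots,1)\in\mathfrak{so}(2\kappa)$ and
$$W=\{\mu\in\mathfrak{so}(n):\mu'\in\mathbb R\mathsf J\}.$$
Let $G=N_{n,2}/W^\perp=\mathbb R^n\times W$, and let $\pi$ be the orthogonal projection onto $W$. The Fourier transform of the heat kernel of $G$ is the restriction of (3.1) to $\mu\in W$. In particular (4.1) holds on $W$.

Fix $0<c'\ll c$. For a $2\kappa\times\nu$ matrix $Z$ with $|Z|\le c'$, set
$$\mu_Z=(I,-Z)^T\,\mathsf J\,(I,-Z)\in W.$$
The null space of $\mu_Z$ is $\{(Zy,y)\}$. It equals $k_Z(0\oplus\mathbb R^\nu)$ for a rotation $k_Z=I+O(|Z|)$.

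Fix $\omega\in\Omega$, and choose $\tilde\omega$ such that $(k_Z^{-1}(0\oplus\tilde\omega)k_Z)''=\omega$. Put $\mu_0=\mu_Z+(0\oplus\tilde\omega)/t\in W$. Let $\Psi$ be a normalized product of two bumps on $W$, adapted respectively to
$$|\mu-\mu_0|\le c'/t\qquad\text{and}\qquad|(k_Z^{-1}(\mu-\mu_0)k_Z)''|\le c't^{-3/2}.$$
On $\operatorname{supp}\Psi$, Lemma 4.2 applies in the frame $k_Z$, and the product appearing there is constant up to $O(c)$.

Apply (4.1) with $U_0=t^2\pi(k_Z(0\oplus V(\xi,\omega))k_Z^{-1})$, and integrate over $x=k_Z(x',t\xi)$. We obtain
$$\int_{\mathbb R^n\times\Gamma_Z}|h_{1+it}|\gtrsim t^{\nu/2},$$
where $\Gamma_Z$ is the $t^{1+\varepsilon}$-neighbourhood of $t^2\pi(k_Z(0\oplus\mathcal V)k_Z^{-1})$.

A matrix $U\in k_Z(0\oplus\mathcal V)k_Z^{-1}$ has range in $\{(Zy,y)\}$. So $U^\times=ZU''$, and $U''$ is uniformly invertible. Since $\pi$ preserves these two blocks,
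$$U^\times(U'')^{-1}=Z+O(t^{-1+\varepsilon})\qquad\text{on }\Gamma_Z.$$
The sets $\Gamma_Z$ are therefore disjoint for $t^{-1+2\varepsilon}$-separated $Z$. Thus $\|h_{1+it}\|_1\gtrsim t^{2\kappa\nu+\nu/2-C\varepsilon}$, and Lemma 1.2 gives $\varsigma(L)\ge2\kappa\nu+\nu/2$.

Finally $\dim W=1+2\kappa\nu+\binom\nu2$. Hence $Q/d\to2$ as $\nu\to\infty$, and
$$\frac Q2-\varsigma(L)\le\kappa+1+\binom\nu2\le\frac32\nu^2\le d^{2/3}.\qquad∎$$

### 5.2 Groups of high step

*Proof of Theorem 3(ii).* Let $\mathfrak g$ have basis $S,X_1,\dots,X_l,Y_1,\dots,Y_l,Z$, with non-zero brackets
$$[X_j,Y_j]=Z,\qquad[S,X_j]=X_{j+1},\qquad[S,Y_{j+1}]=-Y_j.$$
It is stratified, with first layer spanned by $S,X_1,Y_l$. Put $L=-(S^2+X_1^2+Y_l^2)$, and write $g=g_0\exp(sS)$ with $g_0$ in the Heisenberg subgroup.

Let $\mathsf N$ be the nilpotent shift $e_j\mapsto e_{j+1}$ of $\mathbb R^l$. Let $\pi_\tau$ be the unitary representation on $L^2(\mathbb R^l)$ given by $X_j\mapsto\partial_j$, $Y_j\mapsto iy_j$, $Z\mapsto i$ and
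$$\pi_\tau(\exp sS)f(y)=e^{i\tau s}f(e^{-s\mathsf N}y).$$

The positive operator $\pi_\tau(h_1)=e^{-d\pi_\tau(L)}$ has the form $\int e^{i\tau s}A(s)\,ds$. By the Gaussian bounds for $h_1$, the Hilbert–Schmidt norm of $A(s)$ decays faster than any exponential. So we have an analytic family of compact operators, whose norms are positive and tend to $0$ as $\tau\to\infty$.

By Rellich's theorem [Kat66, Ch. VII], on some compact interval there are analytic unit eigenvectors $\phi_\tau$, with eigenvalues $e^{-\lambda(\tau)}$, such that $\lambda'\ne0$. They form a bounded subset of $\mathcal S(\mathbb R^l)$, since $\phi_\tau=e^{\lambda(\tau)}\pi_\tau(h_1)\phi_\tau$.

Take a bump $\chi$ of integral $1$ supported in this interval, and put
$$F_t(g)=\int\chi(\tau)\,e^{(1+it)\lambda(\tau)}\langle\pi_\tau(g)\phi_\tau,\phi_\tau\rangle\,d\tau.$$
Then $\int h_{1+it}F_t=1$. We claim that $\|F_t\|_\infty\lesssim t^{-\lfloor l^2/4\rfloor}$.

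If $|s|\le ct$, the phase $t\lambda(\tau)+s\tau$ is non-stationary, and $F_t(g)$ is negligible.

For any $s$, let $\sigma_i$ be the singular values of $e^{-s\mathsf N}$. By the Schwartz decay of $\phi_\tau$,
$$|\langle\pi_\tau(g)\phi_\tau,\phi_\tau\rangle|\le\sup_a\int|\phi_\tau(e^{-s\mathsf N}y)||\phi_\tau(y+a)|\,dy\lesssim\prod_i\min(1,\sigma_i^{-1}).$$
The product is at most $\|\Lambda^je^{-s\mathsf N}\|^{-1}$ for every $j$. The coefficient of $e_{l-j+1}\wedge\dots\wedge e_l$ in $e^{-s\mathsf N}(e_1\wedge\dots\wedge e_j)$ is a non-zero multiple of $s^{j(l-j)}$. Taking $j=\lfloor l/2\rfloor$ proves the claim for $|s|\ge ct$.

Thus $\|h_{1+it}\|_1\gtrsim t^{\lfloor l^2/4\rfloor}$, and Lemma 1.2 concludes the proof. ∎

## Bibliography

[CG90] L. Corwin, F. P. Greenleaf, *Representations of nilpotent Lie groups and their applications, I*, Cambridge Univ. Press, 1990.

[Chr91] M. Christ, $L^p$ bounds for spectral multipliers on nilpotent groups, *Trans. Amer. Math. Soc.* 328 (1991).

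[Dix96] J. Dixmier, *Enveloping algebras*, Amer. Math. Soc., 1996.

[Heb93] W. Hebisch, Multiplier theorem on generalized Heisenberg groups, *Colloq. Math.* 65 (1993).

[HY26] Z. Han, Z. Yang, A sharp spectral multiplier theorem on the Engel group, arXiv:2610.08976.

[Kah85] J.-P. Kahane, *Some random series of functions*, 2nd ed., Cambridge Univ. Press, 1985.

[Kat66] T. Kato, *Perturbation theory for linear operators*, Springer, 1966.

[Li21] H.-Q. Li, The Carnot–Carathéodory distance on 2-step groups, arXiv:2112.07822.

[LMOPV16] E. Le Donne, R. Montgomery, A. Ottazzi, P. Pansu, D. Vittone, Sard property for the endpoint map on some Carnot groups, *Ann. Inst. H. Poincaré C* 33 (2016).

[MaMe90] G. Mauceri, S. Meda, Vector-valued multipliers on stratified groups, *Rev. Mat. Iberoamericana* 6 (1990).

[Mar10] A. Martini, *Algebras of differential operators on Lie groups and spectral multipliers*, thesis, arXiv:1007.1119.

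[Mar15] A. Martini, Spectral multipliers on Heisenberg–Reiter and related groups, arXiv:1212.0775.

[MM13] A. Martini, D. Müller, $L^p$ spectral multipliers on the free group $N_{3,2}$, *Studia Math.* 217 (2013).

[MM14] A. Martini, D. Müller, Spectral multiplier theorems of Euclidean type on new classes of two-step stratified groups, *Proc. London Math. Soc.* 109 (2014).

[MM16] A. Martini, D. Müller, Spectral multipliers on 2-step groups: topological versus homogeneous dimension, *Geom. Funct. Anal.* 26 (2016).

[MMN23] A. Martini, D. Müller, S. Nicolussi Golo, Spectral multipliers and wave equation for sub-Laplacians: lower regularity bounds of Euclidean type, arXiv:1812.02671.

[MS94] D. Müller, E. M. Stein, On spectral multipliers for Heisenberg and related groups, *J. Math. Pures Appl.* 73 (1994).

[SSS91] A. Seeger, C. D. Sogge, E. M. Stein, Regularity properties of Fourier integral operators, *Ann. of Math.* 134 (1991).
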